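\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathcal N}
\newcommand{\Hh}{\mathcal H}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Id}{Id}
\newcommand{\loc}{\mathrm{loc}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[The Oseen-Frank flow in three dimensions]{Global weak solutions and partial regularity for the Oseen-Frank flow in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35K59, 35B65, 35Q56, 58E20, 76A15}
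\keywords{Oseen-Frank, Ginzburg-Landau, clearing-out, partial regularity, infinite energy}

\begin{abstract}
We construct global weak solutions to the gradient flow of the Oseen-Frank energy in dimension 3, for all positive elastic constants and all initial data with uniformly locally finite energy. At each positive time, they are smooth outside a closed set of locally finite length. The result holds for any coercive quadratic energy and any compact target, and thus extends the three-dimensional case of the theorem of Chen and Struwe to anisotropic energies. The main step is a clearing-out theorem whose proof uses no monotonicity formula.
\end{abstract}

\maketitle

\section{Introduction}

The elastic energy density of a nematic liquid crystal with director $u:\R^3\to\mathbb S^2$ is, in the Oseen-Frank theory, one half of
\[ k_1(\Div u)^2+k_2(u\cdot\curl u)^2+k_3|u\times\curl u|^2+(k_2+k_4)\big(\Tr(\nabla u)^2-(\Div u)^2\big), \]
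where $k_1,k_2,k_3>0$. The last term is a null Lagrangian, so its coefficient has no effect on the equations. As in \cite{HKL}, we replace this coefficient by $k_0=\min(k_1,k_2,k_3)$, and the expression becomes
\[ k_0|\nabla u|^2+(k_1-k_0)(\Div u)^2+(k_2-k_0)(u\cdot\curl u)^2+(k_3-k_0)|u\times\curl u|^2. \]
More generally, let $\N\subset\R^m$ be a smooth compact submanifold without boundary, and let
\begin{equation}\label{def:W}
W(u,p)=\tfrac12A(u)p:p,\qquad u\in\N,\quad p\in\R^{m\times3},
\end{equation}
where $A(u)$ is symmetric, positive definite and smooth in $u$. Denoting by $\Pi(u)$ the orthogonal projection on $T_u\N$, the associated gradient flow is
\begin{equation}\label{of}\tag{OF}
\begin{cases}
\partial_tu=\Pi(u)\big(\Div W_p(u,\nabla u)-W_u(u,\nabla u)\big)&\text{on }\R^3\times(0,+\infty),\\
u(x,0)=u^0(x)&\text{for }x\in\R^3.
\end{cases}
\end{equation}
A \emph{weak solution} is a map $u\in H^1_\loc(\R^3\times[0,+\infty),\N)$, with trace $u^0$, such that
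\begin{equation}\label{weak}
\iint\partial_tu\cdot\psi+W_p(u,\nabla u):\nabla\psi+W_u(u,\nabla u)\cdot\psi=0
\end{equation}
whenever $\psi=\Pi(u)\varphi$ and $\varphi\in C_c^\infty(\R^3\times(0,+\infty),\R^m)$.

When $A=\Id$, this is the heat flow for harmonic maps. Chen and Struwe \cite{CS} obtained global, partially regular solutions in any dimension, as limits of a parabolic Ginzburg-Landau system; see also \cite{Cheng,LW}. Their proof rests on Struwe's monotonicity formula \cite{Str}. For spheres, existence alone also follows from the invariance of the energy under rotations of the target, which puts the equation in divergence form \cite{Chen}.

For unequal elastic constants this invariance is lost, and no monotonicity formula for the scaled energy is known, even for equilibria. Minimizers can still be studied by comparison: their partial regularity is due to Hardt, Kinderlehrer and Lin \cite{HKL} and to Luckhaus \cite{Lu}, and Contreras and Lamy \cite{CL} treated minimizers of the Ginzburg-Landau approximation. For the flow, global weak solutions were constructed in dimension 2 by Hong and Xin \cite{HX}; see also \cite{WW}. In dimension 3 the results that we know of, which are stated for the coupling with a fluid, give strong solutions for short times or small data \cite{HLX,FHM}, and global measure-valued solutions \cite{La}. To our knowledge, the existence of a global weak solution to \eqref{of} has remained open, even for smooth data.

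\medskip

The purpose of this paper is to solve this problem. Following the point of view of D.~C\^ote and R.~C\^ote \cite{CC}, we only bound the initial energy locally:
\begin{equation}\label{in}\tag{$H(M_0)$}
u^0\in H^1_\loc(\R^3,\N),\qquad\forall x\in\R^3,\quad\int_{B(x,1)}|\nabla u^0|^2\le M_0.
\end{equation}
This allows the hedgehog $x/|x|$, or a lattice of point defects. Below, $\mathcal P^3$ is the 3-dimensional Hausdorff measure for the distance $d_P((x,t),(x',t'))=\max(|x-x'|,|t-t'|^{1/2})$.

\begin{thm}\label{thA}
Let $W$ be as in \eqref{def:W}, and let $u^0$ satisfy \eqref{in}. There exist a global weak solution $u$ of \eqref{of} and a relatively closed set $\Sigma_*\subset\R^3\times(0,+\infty)$ with the following properties, where $C$ depends only on $\N$ and $A$.
\begin{enumerate}
\item $u$ is smooth on $(\R^3\times(0,+\infty))\setminus\Sigma_*$.
\item $\Sigma_*$ has locally finite $\mathcal P^3$ measure. For every $t>0$ and $x\in\R^3$, its time slice $\Sigma_*^t$ satisfies
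\[ \Hh^1(\Sigma_*^t\cap B(x,1))\le CM_0(1+t)^{3/2}. \]
\item For every $t>0$ and $x\in\R^3$,
\[ \int_{B(x,1)}|\nabla u(t)|^2+\int_0^t\!\!\int_{B(x,1)}|\partial_tu|^2\le CM_0(1+t)^{3/2}, \]
and $u(t)\to u^0$ in $H^1_\loc$ as $t\to0$.
\item If $\nabla u^0\in L^2(\R^3)$, then for every $t>0$,
\[ \int_{\R^3}W(u,\nabla u)(t)+\int_0^t\!\!\int_{\R^3}|\partial_tu|^2\le\int_{\R^3}W(u^0,\nabla u^0). \]
\end{enumerate}
\end{thm}

The dimensions in (2) are the same as in the isotropic theory \cite{CS,Cheng}. Theorem \ref{thA} comes from an a priori estimate at fixed time, whose simplest form is the following. We write $B_r=B(0,r)$, and $\tau(u)$ for the right-hand side of \eqref{of}.

\begin{thm}\label{thB}
There exist $\eta_0,\alpha,C>0$, depending only on $\N$ and $A$, such that if $u\in H^2(B_1,\N)$ and
\[ \mathcal E:=\int_{B_1}W(u,\nabla u)+|\tau(u)|^2\le\eta_0, \]
then $[u]_{C^{0,\alpha}(B_{1/2})}\le C\sqrt{\mathcal E}$.
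\end{thm}

No minimality or stability is assumed. For smooth harmonic maps such an estimate is due to Schoen \cite{Sch}, and relies on monotonicity.

\medskip

The proof shares two features with \cite{CC}, a work which itself extends that of Bethuel, Orlandi and Smets \cite{BOS}. The first is that the asymptotic analysis of a parabolic Ginzburg-Landau system needs only local bounds on the energy and on the dissipation. The second is the form of this analysis. The limiting energy splits into a diffuse part, carried by a solution of a regular equation, and a concentrated part with density bounded below. Subtracting the stress identity of the diffuse part leaves a balance law for the concentrated part alone.

In \cite{BOS,CC}, this description is a consequence of clearing-out. Here we use a similar one to prove clearing-out. If the energy fails to decay on some ball where it is small, we divide it by the least level at which such a failure occurs. Clearing-out below this level then holds by definition, so that the splitting applies to every blow-up, at any place and scale. The concentrated parts are networks of curves under tension, and we select a piece of line whose density is almost the least possible. We then halve a slab across this line repeatedly, always keeping the half with less energy. The energy per unit height does not increase, and the force across the slab is conserved. These two facts force a concentrated curve to cross the slab at every step, which is impossible for a fixed $H^2$ map.

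Some other ingredients have precedents. Blow-up of defect measures along their tangent planes goes back to Lin \cite{Lin}. Bethuel \cite{Be} proved a clearing-out theorem without monotonicity for planar Allen-Cahn systems, by a different argument. We take rectifiability from Arroyo-Rabasa, De Philippis, Hirsch and Rindler \cite{ADHR}. The passage from good time slices to a parabolic estimate is in the spirit of Melcher's work on the Landau-Lifshitz equation \cite{Me}. We also mention the recent anisotropic Michael-Simon inequalities \cite{FT,DGPR}, which replace monotonicity for varifolds. To produce lower mass bounds they require a pointwise lower bound on the density, and such a bound is what is missing here.

Our argument is specific to dimension 3, and its constants are not explicit. We do not address uniqueness, nor the coupling with the Navier-Stokes equations.

\medskip

In Section 2 we state the clearing-out theorems for a penalized system, and study this system at small energy. In Section 3 we describe the limiting measures and prove clearing-out, including Theorem \ref{thB}. Section 4 contains the proof of Theorem \ref{thA}.

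\section{PDE analysis of the penalized system}

\subsection{Statement of the clearing-out theorems}

Let $\rho_0>0$ be such that the nearest point projection $\pi$ on $\N$ is smooth where $\dist(\cdot,\N)<3\rho_0$. We fix a smooth potential $F$, which is a non-decreasing function of $\dist(u,\N)$, equals $\frac12\dist(u,\N)^2$ for $\dist(u,\N)\le\rho_0$, and is constant for $\dist(u,\N)\ge2\rho_0$. We extend $\Pi$ to $\R^m$ as $\omega(u)\Pi(\pi(u))$, where the cut-off function $\omega$ equals 1 for $\dist(u,\N)\le\rho_0$ and 0 for $\dist(u,\N)\ge2\rho_0$. Then
\begin{equation}\label{PiF}
\Pi\,\nabla F=0\ \text{on }\R^m,\qquad|\nabla F|^2=2F\ \text{near }\N,\qquad D^2F=\Id-\Pi\ \text{on }\N.
\end{equation}

In Section 4 we will have to modify $W$ for large gradients, so we work with a wider class of integrands. Given $\Lambda\ge1$, let $\mathcal W$ be the set of $W\in C^2(\R^m\times\R^{m\times3})$ such that $W(u,0)=0$, $W_p(u,0)=0$ and
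\begin{equation}\label{class}
\Lambda^{-1}\Id\le W_{pp}\le\Lambda\Id,\qquad|W_{up}|\le\Lambda|p|,\qquad3W-p:W_p\ge\Lambda^{-1}|p|^2.
\end{equation}
In particular $W$ is comparable to $|p|^2$, $|W_p|\le\Lambda|p|$ and $|W_u|\le\Lambda|p|^2$. If we extend $A$ as $\omega\,A\circ\pi+(1-\omega)\Id$, the integrand \eqref{def:W} belongs to $\mathcal W$ for $\Lambda$ large. In Sections 2 and 3, constants depend only on $\Lambda$, $\N$, $F$ and $\omega$.

For $W\in\mathcal W$, $\e>0$ and a map $u$ of class $H^2$ with values in $\R^m$, we set
\[ e(u)=W(u,\nabla u)+\frac{F(u)}{\e^2},\qquad\tau(u)=\Div W_p(u,\nabla u)-W_u(u,\nabla u)-\frac{\nabla F(u)}{\e^2}. \]
We also allow $\e=0$. This means that $u$ takes values in $\N$, that $e(u)=W(u,\nabla u)$, and that $\tau(u)=\Pi(u)(\Div W_p-W_u)$. In both cases $e(u)\in L^3$ and $\tau(u)\in L^2$, because $H^2\subset W^{1,6}$.

This setting is invariant under rotations and dilations of the domain. The map $y\mapsto u(x+ry)$ corresponds to the integrand $r^2W(u,p/r)\in\mathcal W$ and to the parameter $\e/r$, and both $e$ and $\tau$ are multiplied by $r^2$.

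\begin{thm}[Clearing-out at fixed time]\label{th1}
There exist $\eta_0,\alpha,C>0$ such that the following holds for all $W\in\mathcal W$ and $\e\ge0$. If $u\in H^2(B_1)$ and $\mathcal E:=\int_{B_1}e(u)+|\tau(u)|^2\le\eta_0$, then
\[ \forall x\in B_{1/2},\ \forall\rho\in(0,\tfrac12],\qquad\frac1\rho\int_{B(x,\rho)}e(u)\le C\rho^{2\alpha}\mathcal E, \]
and $[u]_{C^{0,\alpha}(B_{1/2})}\le C\sqrt{\mathcal E}$.
\end{thm}

Theorem \ref{thB} is the case $\e=0$. We now turn to the evolution equation
\begin{equation}\label{pen}\tag{OF$_\e$}
\partial_tu=\tau(u).
\end{equation}
A solution is called \emph{regular} if it belongs locally to $L^2_tH^2_x\cap H^1_tL^2_x$, and if for every compactly supported Lipschitz function $\phi(x)$, the function $t\mapsto\int e(u)\phi^2$ is absolutely continuous, with
\begin{equation}\label{locen}
\frac d{dt}\int e(u)\phi^2=-\int|\partial_tu|^2\phi^2-2\int\phi\,\partial_tu\cdot\big(W_p(u,\nabla u)\nabla\phi\big).
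\end{equation}
For $z=(x,t)$, we let $P_r(z)=B(x,r)\times(t-r^2,t)$ and $\Psi(z,r)=r^{-3}\iint_{P_r(z)}e(u)$.

\begin{thm}[Parabolic clearing-out]\label{th2}
There exist $\eta_1,\beta,C>0$ such that the following holds for all $W\in\mathcal W$ and $\e\ge0$. If $u$ is a regular solution of \eqref{pen} in $P_r(z_0)$ and $\Psi(z_0,r)\le\eta_1$, then
\[ \forall z,z'\in P_{r/4}(z_0),\qquad|u(z)-u(z')|\le C\Big(\frac{d_P(z,z')}r\Big)^\beta\sqrt{\Psi(z_0,r)}. \]
\end{thm}

Both theorems are proved in Section \ref{sec:end}.

\subsection{The stress tensor and local bounds on the energy}

The stress tensor is the $3\times3$ matrix
\[ T_{ij}(u)=e(u)\delta_{ij}-\partial_iu\cdot W_{p_j}(u,\nabla u). \]
It is not symmetric in general. By \eqref{class}, there is $C_1\ge1$ such that
\begin{equation}\label{trace}
e(u)+|T(u)|\le C_1\Tr T(u),\qquad\Tr T(u)\le3e(u).
\end{equation}
For $u\in H^2$, the chain rule gives
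\begin{equation}\label{divT}
(\Div T(u))_i:=\sum_j\partial_jT_{ij}(u)=-\partial_iu\cdot\tau(u).
\end{equation}
When $\e=0$, we use here that $\partial_iu$ is tangent to $\N$.

For a regular solution, \eqref{locen} and Young's inequality give, for $0<s<1$,
\begin{equation}\label{locen2}
\frac d{dt}\int e(u)\phi^2+(1-s)\int|\partial_tu|^2\phi^2\le\frac Cs\int e(u)|\nabla\phi|^2.
\end{equation}
If $u$ is defined in $P_1=P_1(0)$, we integrate from a time which we average over $(-1,-\frac34)$, and get
\begin{equation}\label{locen3}
\sup_{-3/4<t<0}\int_{B_{3/4}}e(u)+\int_{-3/4}^0\int_{B_{3/4}}|\partial_tu|^2\le C\iint_{P_1}e(u).
\end{equation}

\subsection{The limiting system at small energy}\label{sec:lin}

Let $W_k\in\mathcal W$, $\e_k\ge0$, $c_k\in\R^m$ and $0<\sigma_k\to0$. Let $u_k$ be $H^2_\loc$ maps, with energy $e_k$, tension $\tau_k$ and stress $T_k$. We assume that
\begin{equation}\label{norm}
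w_k:=\frac{u_k-c_k}{\sigma_k}\ \text{is bounded in }L^2_\loc,\qquad\frac{e_k}{\sigma_k^2}\ \text{is bounded in }L^1_\loc.
\end{equation}
The maps $u_k$, but not the constants $c_k$, may also depend on time. We set
\[ f_k=\frac{\tau_k}{\sigma_k},\qquad\mathcal A_k(u,p)=\frac{\partial_pW_k(u,\sigma_kp)}{\sigma_k},\qquad G_k(\xi)=\frac{F(c_k+\sigma_k\xi)}{\e_k^2\sigma_k^2}. \]
If $\e_k=0$, we let $G_k(\xi)$ be $0$ when $c_k+\sigma_k\xi\in\N$, and $+\infty$ otherwise. For compactly supported $\psi\in H^1\cap L^\infty$,
\begin{equation}\label{eqk}
\Big|\int\mathcal A_k(u_k,\nabla w_k):\nabla\psi+\nabla G_k(w_k)\cdot\psi+f_k\cdot\psi\Big|\le\Lambda\sigma_k\int|\nabla w_k|^2|\psi|.
\end{equation}
If $\e_k=0$, the term in $G_k$ is absent and $\psi$ must be tangent to $\N$ at $u_k$.

Along a subsequence, $\sigma_k^{-2}W_k(c_k,\sigma_kp)$ converges in $C^1_\loc$ to a function $W_\infty(p)$, whose gradient is $\Lambda$-Lipschitz and strongly monotone with constant $\Lambda^{-1}$. Note that
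\begin{equation}\label{Ak}
|\mathcal A_k(u,p)-\mathcal A_k(c_k,p)|\le\Lambda\min(|u-c_k|,2)\,|p|.
\end{equation}
By \eqref{norm}, there is a bounded sequence $\xi_k$ with $G_k(\xi_k)$ bounded. Extracting again, we are in one of two cases.

\begin{itemize}
\item[(i)] $\inf\e_k>0$. Then $G_k\ge0$, $D^2G_k$ is uniformly bounded and $D^3G_k\to0$ uniformly. So we may assume that $G_k$ converges in $C^1_\loc$ to a non-negative polynomial of degree at most two. We write it $G(\xi)=|L\xi-\xi_0|^2+g_0$, with $L$ linear and $g_0\ge0$, and we set $V=\R^m$.
\item[(ii)] $\e_k\to0$. Then $\dist(c_k,\N)=O(\sigma_k)$. Replacing $c_k$ by $\pi(c_k)$ preserves \eqref{norm}, so we may assume that $c_k\in\N$ and $c_k\to c$. We set $G=0$ and $V=T_c\N$.
\end{itemize}
Any $L^2_\loc$ limit $w$ of $w_k$ takes values in $V$, since in case (ii) $\dist(u_k,\N)/\sigma_k\to0$ locally in measure. Its energy density and stress tensor are
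\[ g=W_\infty(\nabla w)+G(w),\qquad T^w_{ij}=g\,\delta_{ij}-\partial_iw\cdot\partial_{p_j}W_\infty(\nabla w). \]

\begin{lem}\label{lem:eq}
Assume that $w_k\to w$ in $L^2_\loc$, that $\nabla w_k\to\nabla w$ locally in measure, and that $f_k\rightharpoonup f$ in $L^2_\loc$. Then for every smooth, compactly supported, $V$-valued $\varphi$,
\begin{equation}\label{lim}
\int DW_\infty(\nabla w):\nabla\varphi+\nabla G(w)\cdot\varphi+f\cdot\varphi=0.
\end{equation}
For maps depending on time, the same holds with space-time integrals.
\end{lem}

\begin{proof}
The sequence $\mathcal A_k(u_k,\nabla w_k)$ is bounded in $L^2_\loc$, and converges locally in measure to $DW_\infty(\nabla w)$ by \eqref{Ak}. It therefore converges weakly. In case (i) we take $\psi=\varphi$ in \eqref{eqk}, and use that the $\nabla G_k$ are uniformly Lipschitz. In case (ii) we take $\psi=\Pi(u_k)\varphi$. The term in $G_k$ then vanishes by \eqref{PiF}, while $\psi$ is bounded, and $\psi\to\varphi$, $\nabla\psi\to\nabla\varphi$ in $L^2$.
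\end{proof}

\begin{lem}\label{lem:reg}
Let $w\in H^1(B_1,V)$ solve \eqref{lim} with $f\in L^2(B_1)$. Then $w\in H^2_\loc$, $(\Div T^w)_i=-\partial_iw\cdot f$, and
\begin{equation}\label{L3}
\|g\|_{L^3(B_{1/2})}\le C\int_{B_1}g+|f|^2,
\end{equation}
where $C$ does not depend on $W_\infty$, $G$ or $V$.
\end{lem}

\begin{proof}
Let $D^h$ be a difference quotient and $\phi$ a cut-off function equal to 1 on $B_{1/2}$. We test \eqref{lim} with $D^{-h}(\phi^2D^hw)$. Since $DW_\infty$ is Lipschitz and strongly monotone, and $(\nabla G(\xi)-\nabla G(\xi'))\cdot(\xi-\xi')=2|L(\xi-\xi')|^2$, we obtain
\[ \int\phi^2\big(|\nabla^2w|^2+|L\nabla w|^2\big)\le C\int_{B_1}|\nabla w|^2+|f|^2. \]
The embedding $H^1\subset L^6$, applied to $\nabla w$ and to $Lw-\xi_0$, gives \eqref{L3}. The formula for $\Div T^w$ follows by testing \eqref{lim} with $(X\cdot\nabla)w$, for $X\in C_c^\infty(B_1,\R^3)$.
\end{proof}

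\begin{lem}\label{lem:strong}
Assume that on a ball $B$, $w_k\to w$ uniformly, $\sigma_k^{-2}e_k$ is bounded in $L^1$ and $f_k$ is bounded in $L^2$. Then $\nabla w_k\to\nabla w$ in $L^2_\loc(B)$, and
\[ \sigma_k^{-2}e_k\to g,\qquad\sigma_k^{-2}T_k\to T^w\qquad\text{in }L^1_\loc(B). \]
\end{lem}

\begin{proof}
In case (i), let $\psi_k=w_k-w$. Then $\nabla G_k(w_k)\cdot\psi_k\to0$ and $G_k(w_k)\to G(w)$ uniformly. In case (ii), $u_k\to c$ uniformly, and we let
\[ \psi_k=\Pi(u_k)(w_k-w)+\sigma_k^{-1}\nabla F(u_k). \]
The second term is bounded by $|w_k|$, and its $L^2$ norm is $O(\e_k)$. By \eqref{PiF}, $\nabla G_k(w_k)\cdot\psi_k=2G_k(w_k)$. Moreover, since $\Pi(c)\nabla w=\nabla w$,
\begin{align*}
\nabla\psi_k&=\Pi(u_k)\nabla(w_k-w)+D^2F(u_k)\nabla w_k+O(\sigma_k|\nabla w_k|)\\
&=\nabla(w_k-w)+o_{L^2}(1).
\end{align*}
In both cases $\psi_k$ is uniformly bounded and tends to 0 in $L^2$. We use $\phi\psi_k$ in \eqref{eqk}, where $0\le\phi\in C_c^\infty(B)$. By \eqref{Ak}, $\mathcal A_k(u_k,\nabla w)$ converges strongly in $L^2$, whereas $\nabla(w_k-w)\rightharpoonup0$. It follows that
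\[ \int\phi\,\big(\mathcal A_k(u_k,\nabla w_k)-\mathcal A_k(u_k,\nabla w)\big):\nabla(w_k-w) \]
is $o(1)$ in case (i), and is $o(1)-2\int\phi\,G_k(w_k)$ in case (ii). This integral is at least $\Lambda^{-1}\int\phi|\nabla(w_k-w)|^2$. Hence $\nabla w_k\to\nabla w$ in $L^2_\loc$ and $G_k(w_k)\to G(w)$ in $L^1_\loc$. The convergence of the energy and of the stress follows.
\end{proof}

\section{Limiting measures and proof of clearing-out}

By \eqref{L3} and H\"older's inequality, there is $C_2$ such that the solutions of \eqref{lim} with $f=0$ satisfy
\begin{equation}\label{lindecay}
\frac1\theta\int_{B_\theta}g\le C_2\theta\int_{B_1}g\qquad\text{for }0<\theta\le\frac12.
\end{equation}
We fix $\theta=1/(8C_2+8)$. Given $u\in H^2(B_1)$, a number $H>0$ and a ball $B(x,r)\subset B_1$, let
\[ \Theta(x,r)=\frac1r\int_{B(x,r)}e(u)+rH. \]
We say that $B(x,r)$ is \emph{bad} if $\Theta(x,\theta r)>\frac12\Theta(x,r)$.

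\begin{prop}\label{prop:decay}
There exists $\eta>0$ such that, for all $W\in\mathcal W$, $\e\ge0$, $u\in H^2(B_1)$ and $H>0$ with $\int_{B_1}|\tau(u)|^2\le\eta H$, every bad ball satisfies $\Theta(x,r)>\eta$.
\end{prop}

The proof is by contradiction, and occupies the next three paragraphs.

\subsection{Normalization and blow-ups}

Assume that for each $k\ge1$ there are $W_k,\e_k,u_k,H_k$, with $\int_{B_1}|\tau(u_k)|^2\le H_k/k$, and a bad ball on which $\Theta_k\le1/k$. We define
\[ \sigma_k^2=\inf\{\Theta_k(x,r):\ B(x,r)\subset B_1\text{ is bad for }u_k\}\le\frac1k. \]
This number is positive. Indeed, by H\"older's inequality,
\[ \Theta_k(x,\theta r)\le\theta r\big(C\|e(u_k)\|_{L^3(B(x,r))}+H_k\big). \]
For fixed $k$, this is at most $rH_k/2$ when $r$ is small, uniformly in $x$. So the radii of bad balls are bounded below, and so is $\Theta_k\ge rH_k$.

A ball with $\Theta_k<\sigma_k^2$ is not bad. By induction,
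\begin{equation}\label{free}
\Theta_k(x,r)<\sigma_k^2\quad\Longrightarrow\quad\forall j\ge0,\quad\Theta_k(x,\theta^jr)\le2^{-j}\sigma_k^2.
\end{equation}

\begin{defi}
Let $U\subset\R^3$ be open and connected. Consider, along a subsequence, points $x_k$ and radii $r_k$ such that $x_k+r_kK\subset B_1$ for every compact $K\subset U$ and large $k$. Let $e_k$, $T_k$, $\tau_k$ be the energy, stress and tension of the rescaled maps $y\mapsto u_k(x_k+r_ky)$. If $r_kH_k/\sigma_k^2$ is bounded, and if
\[ \sigma_k^{-2}e_k\rightharpoonup\mu,\qquad\sigma_k^{-2}T_k\rightharpoonup T \]
as Radon measures on $U$, we say that $(\mu,T)$ is a \emph{blow-up} on $U$.
\end{defi}

We stress that all blow-ups are normalized by the same numbers $\sigma_k$. For each of them,
\begin{equation}\label{notension}
\sigma_k^{-2}\int|\tau_k|^2\le\frac{r_kH_k}{k\sigma_k^2}\to0,\qquad\text{hence}\qquad\sigma_k^{-2}\Div T_k\to0\ \text{in }L^1_\loc(U),
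\end{equation}
by \eqref{divT}. We take for $c_k$ the mean of the rescaled map on a fixed ball of $U$. Poincar\'e's inequality gives \eqref{norm}, and after extraction $w_k\to w$ in $L^2_\loc(U)$, with the notation of Section \ref{sec:lin}.

\subsection{Diffuse part and concentration set}

We will use the following case of \cite[Theorem 1.5]{ADHR}, in which the operator is the row-wise divergence and the dimension is 1. The cone condition of that theorem holds because a matrix which annihilates every vector is zero.

\begin{thm}[\cite{ADHR}]\label{th:rect}
Let $S$ be a matrix-valued Radon measure on $U$ with $\Div S=0$. Assume that $|S|$ has positive upper 1-density $|S|$-almost everywhere. Then $S=(b\otimes\mathbf t)\,\Hh^1\llcorner R$, where $R$ is 1-rectifiable with unit tangent $\mathbf t$, and $b$ takes values in $\R^3$. For $\Hh^1$-almost every $y\in R$, the measures $s^{-1}S(y+s\,\cdot)$ converge to $(b(y)\otimes\mathbf t(y))\,\Hh^1\llcorner\R\mathbf t(y)$ as $s\to0$.
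\end{thm}

The concentration set of a blow-up is
\[ \Sigma=\Big\{y\in U:\ \liminf_{s\to0}\frac{\mu(\overline B(y,s))}s\ge\frac14\Big\}. \]

\begin{lem}\label{lem:split}
For any blow-up, the following holds.
\begin{enumerate}
\item $\Sigma$ is closed in $U$, and has locally finite $\Hh^1$ measure. In $L^1_\loc(U\setminus\Sigma)$, $\sigma_k^{-2}e_k\to g$ and $\sigma_k^{-2}T_k\to T^w$.
\item $w$ solves \eqref{lim} in the whole of $U$, with $f=0$.
\item $T=T^w\,dy+S$, where $S=T\llcorner\Sigma$ and $\Div S=0$. The measure $\nu=\Tr S$ satisfies $|S|\le C_1\nu$, and its support is $\Sigma$.
\item $\Sigma$ is 1-rectifiable, $S=(b\otimes\mathbf t)\,\Hh^1\llcorner\Sigma$ and $\nu=\vartheta\,\Hh^1\llcorner\Sigma$, where $\vartheta=b\cdot\mathbf t\ge1/(8C_1)$ almost everywhere on $\Sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $y\notin\Sigma$. Since $r_kH_k/\sigma_k^2$ is bounded, there is a small $s>0$ such that $\Theta_k(x_k+r_ky,r_ks)<\sigma_k^2/4$ for large $k$. For $y'\in B(y,s/2)$ we then have $\Theta_k(x_k+r_ky',r_ks/2)<\sigma_k^2$. Defining $\alpha$ by $\theta^{2\alpha}=\frac12$, we get from \eqref{free}
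\[ \frac1\rho\int_{B(y',\rho)}\frac{e_k}{\sigma_k^2}\le C\Big(\frac\rho s\Big)^{2\alpha}\qquad\text{for }\rho\le\frac s2. \]
Thus $B(y,s/2)$ does not meet $\Sigma$, and $\Sigma$ is closed. By Morrey's lemma, $w_k$ is bounded in $C^{0,\alpha}$ near $y$, and so converges uniformly there. Lemma \ref{lem:strong} gives the convergences in (1). The lower bound on the density implies $\Hh^1\llcorner\Sigma\le C\mu$, which completes (1).

As $\Sigma$ is Lebesgue negligible, $\nabla w_k\to\nabla w$ locally in measure in $U$. So (2) follows from Lemma \ref{lem:eq} and \eqref{notension}.

The decomposition in (3) follows from (1). We have $\Div T=0$ by \eqref{notension} and $\Div T^w=0$ by Lemma \ref{lem:reg}. Subtracting, $\Div S=0$. Passing to the limit in \eqref{trace} and restricting to $\Sigma$, we get $\mu\llcorner\Sigma+|S|\le C_1\nu$. Since $g\in L^3_\loc$, the measure $g\,dy$ has zero 1-density at every point. Therefore
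\begin{equation}\label{lowdens}
\forall y\in\Sigma,\qquad\liminf_{s\to0}\frac{\nu(\overline B(y,s))}{2s}\ge\frac1{8C_1}.
\end{equation}
This completes (3), and allows us to apply Theorem \ref{th:rect}, with $R\subset\Sigma$. It also gives $\Hh^1\llcorner\Sigma\le C\nu$, so that $\Hh^1(\Sigma\setminus R)=0$. The bound on $\vartheta$ is \eqref{lowdens}.
\end{proof}

\begin{lem}\label{lem:nontrivial}
There exists a blow-up with $\Sigma\ne\varnothing$.
\end{lem}

\begin{proof}
Choose bad balls with $\sigma_k^2\le\Theta_k(x_k,r_k)\le2\sigma_k^2$. A subsequence defines a blow-up on $B_1$, with $\int_{B_1}g\le2$. If $\Sigma$ were empty, Lemma \ref{lem:split} and \eqref{lindecay} would give
\[ \limsup_{k\to\infty}\sigma_k^{-2}\,\Theta_k(x_k,\theta r_k)\le2C_2\theta+2\theta=\frac14. \]
But the balls are bad, so that $\Theta_k(x_k,\theta r_k)>\sigma_k^2/2$.
\end{proof}

Let $\vartheta_*$ be the infimum, over all blow-ups with $\Sigma\ne\varnothing$, of the essential infimum of $\vartheta$ on $\Sigma$. By the last two lemmas, $0<\vartheta_*<+\infty$, and
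\begin{equation}\label{least}
\nu\ge\vartheta_*\,\Hh^1\llcorner\Sigma\qquad\text{for every blow-up}.
\end{equation}

\subsection{A line of almost least density persists at all scales}

We now complete the proof of Proposition \ref{prop:decay}. Let $\kappa=1/(20C_1)$. If $I$ is an interval, $I^\flat$ denotes the concentric open interval of length $(1-\kappa)|I|$. Let
\[ U_0=(-5,5)^2\times(0,1),\qquad K=[-1,1]^2\times[\tfrac\kappa2,1-\tfrac\kappa2]. \]
By \eqref{L3}, \eqref{trace} and a covering argument, there is $C_3$ such that any blow-up on $U_0$ with $(\Tr T)(U_0)\le2\vartheta_*$ satisfies
\begin{equation}\label{equi}
\|\Tr T^w\|_{L^3(K)}\le C_3\vartheta_*.
\end{equation}
We fix $\delta>0$ with $C_3\delta^{2/3}\le\kappa$.

\medskip

\emph{Step 1. Choice of a line.} Take a blow-up, and a point $y_0\in\Sigma$ at which the convergence in Theorem \ref{th:rect} holds and
\[ \vartheta_0:=\vartheta(y_0)\in[\vartheta_*,(1+\kappa)\vartheta_*]. \]
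After a rotation, $\mathbf t(y_0)$ is the third basis vector $\mathbf e_3$. Since $T^w\in L^3_\loc$, the measures $s^{-1}T(y_0+s\,\cdot)$ have the same limit as $s^{-1}S(y_0+s\,\cdot)$. By a diagonal extraction, this limit is itself a blow-up, on $\R^3$. Indeed the convergence of the traces bounds the energy, by \eqref{trace}, and $r_kH_k/\sigma_k^2$ only decreases when the radii do. Writing $N_k=\sigma_k^{-2}T_k$ and $m_k=\Tr N_k\ge0$ for this new sequence, we have
\begin{equation}\label{line}
N_k\rightharpoonup(b\otimes\mathbf e_3)\,\Hh^1\llcorner\R\mathbf e_3,\qquad m_k\rightharpoonup\vartheta_0\,\Hh^1\llcorner\R\mathbf e_3,\qquad b_3=\vartheta_0.
\end{equation}

\emph{Step 2. Conservation of the force.} We write $y=(y',y_3)$ and $D=(-11,11)^2$. Let $\zeta\in C_c^\infty(D,[0,1])$ be equal to 1 on $[-10,10]^2$, and set
\[ \Phi_k(y_3)=\int_D\zeta(y')\,(N_k)_{33}(y',y_3)\,dy'. \]
Then
\[ \Phi_k'=\int_D\zeta\,(\Div N_k)_3+\partial_1\zeta\,(N_k)_{31}+\partial_2\zeta\,(N_k)_{32}\ dy'. \]
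This tends to 0 in $L^1(0,1)$. For the first term we use \eqref{notension}. For the others we use $|N_k|\le C_1m_k$ and \eqref{line}, as $\nabla\zeta$ vanishes near the axis. Since $\int_0^1\Phi_k\to\vartheta_0$, we conclude that
\begin{equation}\label{flux}
\Phi_k\to\vartheta_0\quad\text{uniformly on }(0,1).
\end{equation}

\emph{Step 3. Halving the slab.} For each $k$, we define open intervals $I_j$ of length $\ell_j=2^{-j}$ as follows: $I_0=(0,1)$, and $I_{j+1}$ is a half of $I_j$ for which $\int_{D\times I_{j+1}}m_k$ is least. By \eqref{line}, for $k$ large,
\begin{equation}\label{slab}
\forall j\ge0,\qquad\frac1{\ell_j}\int_{D\times I_j}m_k\le\int_{D\times I_0}m_k\le(1+2\kappa)\vartheta_*.
\end{equation}
Consider the following property.
\begin{quote}
$(\mathrm P_j)$ There exist $q\in\R^2$ with $|q|_\infty\le10(1-\ell_j)$, and a Borel set $E\subset\big(q+(-\ell_j,\ell_j)^2\big)\times I_j^\flat$, such that
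\[ |E|\le\delta\ell_j^3\qquad\text{and}\qquad\int_Em_k\ge(1-2\kappa)\vartheta_*\ell_j. \]
\end{quote}
For $k$ large, $(\mathrm P_0)$ holds by \eqref{line}, with $E$ a thin open tube around the axis. On the other hand, $m_k\in L^3(D\times I_0)$, and $\int_Em_k\le\delta^{2/3}\ell_j^2\|m_k\|_{L^3}$. So for fixed $k$, $(\mathrm P_j)$ fails when $j$ is large. Hence there is $j_k$ such that
\begin{equation}\label{last}
(\mathrm P_{j_k})\text{ holds and }(\mathrm P_{j_k+1})\text{ fails}.
\end{equation}

We rescale so that the box $(q+(-\ell_{j_k},\ell_{j_k})^2)\times I_{j_k}$ given by $(\mathrm P_{j_k})$ becomes $(-1,1)^2\times(0,1)$. We denote the rescaled objects by $\tilde N_k$, $\tilde m_k$, $\tilde\zeta_k$, $\tilde E_k$, and the rescaled slab $D\times I_{j_k}$ by $Z_k$. The bound on $q$ ensures that $U_0\subset Z_k$ and $\tilde\zeta_k=1$ on $U_0$. By \eqref{slab}, \eqref{flux} and $(\mathrm P_{j_k})$,
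\begin{gather}
\int_{Z_k}\tilde m_k\le(1+2\kappa)\vartheta_*,\qquad\int_{Z_k}\tilde\zeta_k(\tilde N_k)_{33}\to\vartheta_0\ge\vartheta_*,\label{Z}\\
\tilde E_k\subset K,\qquad|\tilde E_k|\le\delta,\qquad\int_{\tilde E_k}\tilde m_k\ge(1-2\kappa)\vartheta_*.\label{E}
\end{gather}
Along a subsequence we obtain a blow-up on $U_0$. From now on, $T$, $T^w$, $S$, $\nu$ and $\Sigma$ refer to this blow-up. We may also assume that $I_{j_k+1}$ becomes a fixed half $J$ of $(0,1)$.

\medskip

\emph{Step 4. The concentrated part carries the force.} Let $O\Subset U_0$ be an open neighborhood of $\Sigma\cap K$. On $K\setminus O$, $\tilde m_k$ converges to $\Tr T^w$ in $L^1$. By \eqref{E} and \eqref{equi},
\[ (1-2\kappa)\vartheta_*\le(\Tr T)(\overline O)+C_3\delta^{2/3}\vartheta_*. \]
Shrinking $O$, and then using \eqref{Z}, we get
\begin{equation}\label{nuK}
\nu(K)\ge(1-3\kappa)\vartheta_*,\qquad\nu(U_0\setminus K)\le5\kappa\vartheta_*.
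\end{equation}
Let $\chi\in C_c(U_0,[0,1])$ be equal to 1 on $\Sigma\cap K$. As $0\le\tilde\zeta_k-\chi\le1-\chi$,
\[ \limsup_{k\to\infty}\Big|\int_{Z_k}(\tilde\zeta_k-\chi)(\tilde N_k)_{33}\Big|\le C_1\limsup_{k\to\infty}\int_{Z_k}(1-\chi)\tilde m_k\le5C_1\kappa\vartheta_*=\frac{\vartheta_*}4. \]
So $\int\chi\,dT_{33}\ge\frac34\vartheta_*$ by \eqref{Z}. We let $\chi$ decrease to the indicator function of $\Sigma\cap K$, and use \eqref{nuK} again, to obtain
\begin{equation}\label{S33}
S_{33}(K)\ge\tfrac34\vartheta_*,\qquad|S|(U_0\setminus K)\le\tfrac14\vartheta_*.
\end{equation}

\emph{Step 5. The concentration set crosses the next slab.} We begin with an observation. Let $Q\Subset(-5,5)^2$ be an open rectangle and $I\subset(0,1)$ an open interval, such that $\partial Q\times I$ does not meet $\Sigma$. Since $\Sigma$ is closed in $U_0$, $S\llcorner(Q\times I)$ is divergence free in $\R^2\times I$. Testing its third row with functions of $y_3$, we see that the image of $S_{33}\llcorner(Q\times I)$ on the vertical axis is a constant multiple of Lebesgue measure on $I$. We call this constant the flux in $Q\times I$. If it is not zero, then $\Sigma$ meets $Q\times\{y_3\}$ for almost every $y_3\in I$.

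By \eqref{least} and \eqref{Z}, $\Hh^1(\Sigma)\le1+2\kappa<2$. The projections of $\Sigma$ on the two horizontal axes thus have measure less than 2. So there is an open rectangle $Q_1$, with $[-1,1]^2\subset Q_1\subset(-3,3)^2$, such that $\partial Q_1\times(0,1)$ does not meet $\Sigma$. By \eqref{S33}, the flux in $Q_1\times(0,1)$ is at least $\vartheta_*/2$. The flux in $Q_1\times J$ is the same.

By \eqref{slab} for $j=j_k+1$, and \eqref{least}, the part of $\Sigma$ with $y_3\in J$ has length at most $(1+2\kappa)/2<1$. So there is a translate of the grid of unit squares of $\R^2$ whose edges avoid the projection of this part on $\R^2$. The flux in $Q_1\times J$ is the sum of the fluxes in $(Q_1\cap Q)\times J$, over the open squares $Q$ of the grid. One of these fluxes is not zero, say for $Q=Q_2$. Then $Q_2\subset(-4,4)^2$ and
\[ \nu(Q_2\times J^\flat)\ge\vartheta_*\,\Hh^1\big(\Sigma\cap(Q_2\times J^\flat)\big)\ge\vartheta_*|J^\flat|=\frac{(1-\kappa)\vartheta_*}2. \]
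As $\Sigma$ is Lebesgue negligible, there is an open set $E\subset Q_2\times J^\flat$ which contains $\Sigma\cap(Q_2\times J^\flat)$ and has volume at most $\delta/8$. It satisfies
\[ \liminf_{k\to\infty}\int_E\tilde m_k\ge\nu(E)\ge\frac{(1-\kappa)\vartheta_*}2>\frac{(1-2\kappa)\vartheta_*}2. \]
We scale back. The square $Q_2$ becomes $q'+(-\ell_{j_k+1},\ell_{j_k+1})^2$, with
\[ |q'|_\infty\le10(1-\ell_{j_k})+4\ell_{j_k}\le10(1-\ell_{j_k+1}). \]
So $(\mathrm P_{j_k+1})$ holds for $k$ large. This contradicts \eqref{last}, and Proposition \ref{prop:decay} is proved. \qed

\subsection{End of the proof of clearing-out}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{th1}]
We may assume $\mathcal E>0$, and we take $H=\mathcal E/\eta$. For $x\in B_{1/2}$, we have $\Theta(x,\frac12)\le(2+\frac1{2\eta})\mathcal E$, which is at most $\eta$ if $\eta_0$ is small. By Proposition \ref{prop:decay} and induction, $\Theta(x,\theta^j/2)\le2^{-j}\Theta(x,\frac12)$ for all $j$. This is the first estimate, with $\theta^{2\alpha}=\frac12$. The second follows by Morrey's lemma.
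\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
We first show that there exist $\theta_1\in(0,\frac14)$ and $\eta_2>0$ such that
\begin{equation}\label{pardecay}
\Psi(z,r)\le\eta_2\quad\Longrightarrow\quad\Psi(z,\theta_1r)\le\tfrac12\Psi(z,r).
\end{equation}
The value of $\theta_1$ is fixed below. If no $\eta_2$ is suitable, scaling provides regular solutions $u_k$ in $P_1$ with
\[ \sigma_k^2:=\iint_{P_1}e_k\to0,\qquad\theta_1^{-3}\iint_{P_{\theta_1}}e_k>\frac{\sigma_k^2}2. \]
Let $Z=B_{3/4}\times(-\frac34,0)$, and let $c_k$ be the mean of $u_k$ on $Z$. We use the notation of Section \ref{sec:lin}, with $f_k=\partial_tw_k$. By \eqref{locen3},
\begin{equation}\label{parbd}
\sup_{-3/4<t<0}\int_{B_{3/4}}\frac{e_k}{\sigma_k^2}+\iint_Z|\partial_tw_k|^2\le C.
\end{equation}
After extraction, $w_k(t)\to w(t)$ in $L^2(B_{3/4})$, uniformly in $t$. By lower semicontinuity, $g$ and $\partial_tw$ also satisfy the bound \eqref{parbd}.

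We claim that
\[ d_k(t):=\int_{B_{5/8}}|\nabla w_k(t)-\nabla w(t)|^2+|\sigma_k^{-2}e_k(t)-g(t)| \]
tends to 0 in $L^1(-\frac34,0)$. These functions are uniformly bounded. Given $M>0$, let $\mathcal G_k$ be the set of times at which $u_k(t)\in H^2(B_{3/4})$, \eqref{pen} holds, and $\int_{B_{3/4}}|f_k(t)|^2\le M$. Its complement has measure at most $C/M$.

Fix $t$, and a subsequence along which $t\in\mathcal G_k$. For $k$ large, Theorem \ref{th1} applies to $u_k(t)$ on balls of a fixed radius, and bounds $w_k(t)$ in $C^{0,\alpha}_\loc(B_{3/4})$. Then Lemma \ref{lem:strong} gives $d_k(t)\to0$. Hence $d_k\mathbf 1_{\mathcal G_k}\to0$ pointwise, and $\limsup\int d_k\le C/M$ by dominated convergence. As $M$ is arbitrary, the claim follows.

By Lemma \ref{lem:eq}, $w$ solves \eqref{lim} in $B_{5/8}\times(-\frac34,0)$ with $f=\partial_tw$. Let $v=(w(t)-w(t-h))/h$, and let $\phi(x,t)$ be a cut-off function. We test the difference of the equations at times $t$ and $t-h$ with $v\phi^2$. Since $DW_\infty$ is Lipschitz and strongly monotone, and $\nabla G$ is monotone,
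\[ \frac d{dt}\int|v|^2\phi^2\le C\int|v|^2\big(|\nabla\phi|^2+|\phi\,\partial_t\phi|\big). \]
Letting $h\to0$, we find $\int_{B_{1/2}}|\partial_tw(t)|^2\le C$ for almost every $t\in(-\frac12,0)$. For these times, Lemma \ref{lem:reg} gives $\|g(t)\|_{L^3(B_{1/4})}\le C$. Therefore
\[ \frac12\le\theta_1^{-3}\iint_{P_{\theta_1}}g\le C_4\theta_1, \]
where $C_4$ depends neither on $\theta_1$ nor on the sequence. Choosing $\theta_1<1/(2C_4)$ proves \eqref{pardecay}.

Now let $\eta_1=\eta_2/8$. For $z\in P_{r/2}(z_0)$, we have $\Psi(z,r/2)\le8\Psi(z_0,r)\le\eta_2$, and we can iterate \eqref{pardecay}. Let $\theta_1^{2\beta}=\frac12$, and let $\bar u$ be the mean of $u$ on $P_\rho(z)$. For $\rho\le r/4$, Poincar\'e's inequality and \eqref{locen3} give
\begin{align*}
\frac1{\rho^5}\iint_{P_\rho(z)}|u-\bar u|^2&\le\frac C{\rho^3}\iint_{P_\rho(z)}|\nabla u|^2+\rho^2|\partial_tu|^2\\
&\le C\Psi(z,2\rho)\le C\Big(\frac\rho r\Big)^{2\beta}\Psi(z_0,r).
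\end{align*}
Campanato's characterization of H\"older functions concludes the proof.
\end{proof}

\section{Evolution of the limiting map}

In this section we prove Theorem \ref{thA}. From now on $W$ is the integrand \eqref{def:W}, with $A$ extended to $\R^m$ as in Section 2.

\subsection{Approximate solutions and bounds on the energy}

Since $A$ depends on $u$, the potential alone does not ensure that \eqref{pen} has global regular solutions. Adding a term such as $\e^2|\nabla u|^4$ would destroy the positivity of the trace in \eqref{trace}. Instead, we remove the dependence on $u$ for large gradients, slowly on a logarithmic scale.

Let $\chi\in C^\infty(\R,[0,1])$ be equal to 1 on $(-\infty,0]$ and to 0 on $[1,+\infty)$. For $0<\e\le\frac12$ and $0<\gamma\le1$, set
\[ \chi_\e(p)=\chi\big(\gamma\ln(\e|p|)\big),\qquad W_\e(u,p)=\chi_\e(p)W(u,p)+(1-\chi_\e(p))\frac{|p|^2}2. \]
We have $|p||D\chi_\e|+|p|^2|D^2\chi_\e|\le C\gamma$. Hence $|\partial_u\partial_pW_\e|\le C|p|$, and
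\[ \partial_p^2W_\e=\chi_\e A+(1-\chi_\e)\Id+O(\gamma),\qquad3W_\e-p:\partial_pW_\e=W_\e+O(\gamma)|p|^2. \]
We fix $\gamma$ so small that all the $W_\e$ belong to $\mathcal W$, with $\Lambda$ independent of $\e$. Note that $W_\e=W$ for $|p|\le1/\e$. We write $e_\e$ for the energy density associated with $W_\e$ and $\e$.

Let $u^0_\e$ be equal to $u^0$ on $(-1/\e,1/\e)^3$, and extend it to $\R^3$ by even reflections. It is periodic, takes values in $\N$, and satisfies $(H(8M_0))$.

\begin{lem}\label{lem:exist}
Equation \eqref{pen} with integrand $W_\e$ has a global, periodic, regular solution $u_\e$ with initial data $u_\e^0$. For $y\in\R^3$, $R\ge1$, $0<s<1$ and $\phi^2=e^{-|x-y|/R}$,
\begin{equation}\label{weighted}
\int e_\e(u_\e(t))\phi^2+(1-s)\int_0^t\!\!\int|\partial_tu_\e|^2\phi^2\le\exp\Big(\frac{Ct}{sR^2}\Big)\int e_\e(u^0_\e)\phi^2.
\end{equation}
\end{lem}

\begin{proof}
For fixed $\e$, $\partial_uW_\e$ and all the second derivatives of $W_\e$ and $F$ are bounded, and $\partial_p^2W_\e\ge\Lambda^{-1}\Id$. So $W_\e(u,p)+\e^{-2}F(u)+C_\e|u|^2$ is convex in $(u,p)$ for some $C_\e$. On the torus, the energy is therefore a convex lower semicontinuous functional on $L^2$, with domain $H^1$, minus $C_\e\|u\|_{L^2}^2$. For data in the domain, such a functional has a global gradient flow, with $\partial_tu_\e\in L^2_{t,x}$ and non-increasing energy \cite[Chapter III]{Br}.

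For almost every $t$, the map $u_\e(t)$ solves $\tau(u_\e)=\partial_tu_\e$ in the sense of distributions. Difference quotients give
\[ \|\nabla^2u_\e(t)\|_{L^2}\le C_\e\big(1+\|\nabla u_\e(t)\|_{L^2}+\|\partial_tu_\e(t)\|_{L^2}\big). \]
Thus $u_\e\in L^2_tH^2_x\cap H^1_tL^2_x\subset C_tH^1_x$, locally in time. For a smooth map $v$,
\[ \frac d{dt}\int e_\e(v)\phi^2=-\int\tau(v)\cdot\partial_tv\,\phi^2-2\int\phi\,\partial_tv\cdot\big(\partial_pW_\e(v,\nabla v)\nabla\phi\big). \]
As the second derivatives of $W_\e$ are bounded and continuous, $\tau$ is continuous from $L^2_tH^2_x$ to $L^2_{t,x}$. The identity extends to $u_\e$ by density, and this is \eqref{locen}.

By periodicity, \eqref{locen2} holds for the exponentially decaying weight $\phi$. Since $|\nabla\phi|\le\phi/R$, Gronwall's lemma gives \eqref{weighted}.
\end{proof}

Covering $\R^3$ by unit balls, we see that $\int e_\e(u_\e^0)\phi^2\le CM_0R^3$. With $R=\sqrt{1+t}$ and $s=\frac12$, we obtain for all $y$ and $t$
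\begin{equation}\label{uloc}
\int_{B(y,1)}e_\e(u_\e(t))+\int_0^t\!\!\int_{B(y,1)}|\partial_tu_\e|^2\le CM_0(1+t)^{3/2}.
\end{equation}
So there is a sequence $\e\to0$ along which $u_\e\rightharpoonup u$ in $H^1_\loc(\R^3\times[0,+\infty))$, $u_\e(t)\rightharpoonup u(t)$ in $H^1_\loc(\R^3)$ for every $t$, and
\[ e_\e(u_\e)\,dx\,dt\rightharpoonup\mu_*\quad\text{as Radon measures}. \]
The map $u$ takes values in $\N$, is continuous in time with values in $L^2_\loc$, and $u(0)=u^0$. The bound in (3) follows from \eqref{uloc}.

By convexity,
\[ W_\e(u_\e,\nabla u_\e)\ge W_\e(u_\e,\nabla u)+\partial_pW_\e(u_\e,\nabla u):\nabla(u_\e-u). \]
This allows us to pass to the limit in \eqref{weighted}:
\[ \int W(u,\nabla u)(t)\,\phi^2+(1-s)\int_0^t\!\!\int|\partial_tu|^2\phi^2\le\exp\Big(\frac{Ct}{sR^2}\Big)\int W(u^0,\nabla u^0)\,\phi^2. \]
Letting $R\to+\infty$ and then $s\to0$ gives (4). Letting instead $t\to0$, and using the uniform convexity of $W$ in $p$, we see that the weak convergence $u(t)\rightharpoonup u^0$ in $H^1_\loc$ is strong. This completes (3).

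\subsection{The singular set}

For $z=(x,t)$, let $\Gamma_r(z)=\overline B(x,r)\times[t-r^2,t+r^2]$. We define
\[ \Sigma_*=\big\{z=(x,t):\ t>0,\ \mu_*(\Gamma_r(z))\ge\eta_1r^3\text{ for all }0<r<\sqrt t\big\}. \]
Since $z\mapsto\mu_*(\Gamma_r(z))$ is upper semicontinuous, $\Sigma_*$ is relatively closed.

Let $K$ be a compact subset of $\R^3\times(0,+\infty)$. For $r$ small, a family of disjoint cylinders $\Gamma_r(z_i)$ centered on $\Sigma_*\cap K$ has at most $C(K)M_0r^{-3}$ elements. If the family is maximal, the $\Gamma_{2r}(z_i)$ cover $\Sigma_*\cap K$. So $\mathcal P^3(\Sigma_*\cap K)<+\infty$.

In the same way, take $n$ disjoint closed balls of small radius $r$ centered on $\Sigma_*^t\cap B(x,1)$. By \eqref{uloc},
\[ n\,\eta_1r^3\le\mu_*\big(\overline B(x,2)\times[t-r^2,t+r^2]\big)\le CM_0(1+t)^{3/2}r^2. \]
This bounds $nr$, and (2) follows.

\subsection{Convergence outside \texorpdfstring{$\Sigma_*$}{the singular set} and end of the proof}

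Let $z=(x,t)\notin\Sigma_*$, with $t>0$. For some $r<\sqrt t$ and all small $\e$ in our sequence, $\iint_{\Gamma_r(z)}e_\e(u_\e)<\eta_1r^3$. We apply Theorem \ref{th2} with $z_0=(x,t+r^2/32)$. The $u_\e$ are uniformly H\"older continuous on $P=P_{r/4}(z_0)$, which is a neighborhood of $z$. So $u$ is H\"older continuous on $P$, and $u_\e\to u$ uniformly there.

We argue as in Lemma \ref{lem:strong}, with
\[ \psi_\e=\Pi(u_\e)(u_\e-u)+\nabla F(u_\e). \]
This map tends to 0 uniformly on $P$, and $\nabla F(u_\e)\cdot\psi_\e\ge0$. By \eqref{PiF} and $\Pi(u)\nabla u=\nabla u$, we have $\nabla\psi_\e-\nabla(u_\e-u)\to0$ in $L^2(P)$. We test \eqref{pen} with $\phi\psi_\e$, where $0\le\phi\in C_c^\infty(P)$. As $\partial_tu_\e$ and $\partial_uW_\e(u_\e,\nabla u_\e)$ are bounded in $L^1(P)$, we find
\[ \limsup_{\e\to0}\iint\phi\,\partial_pW_\e(u_\e,\nabla u_\e):\nabla(u_\e-u)\le0. \]
Since $\partial_pW_\e(u_\e,\nabla u)\to W_p(u,\nabla u)$ in $L^2(P)$, strong monotonicity yields $\nabla u_\e\to\nabla u$ in $L^2_\loc(P)$. We now test \eqref{pen} with $\Pi(u_\e)\varphi$. The potential disappears by \eqref{PiF}, and all the other terms converge. Thus \eqref{weak} holds when $\varphi$ is supported outside $\Sigma_*$. By approximation, it also holds for bounded $\varphi\in L^2_tH^1_x$ with such a support.

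To prove (1), write $u=\Xi(v)$ near $z$, where $\Xi$ is a chart of $\N$ with $\Xi(0)=u(z)$ and $D\Xi(0)$ isometric. We use test maps of the form $D\Xi(v)(D\Xi(v)^TD\Xi(v))^{-1}\varphi$, and find that $v$ solves
\[ \partial_tv-\Div(a(v)\nabla v)=h(v)(\nabla v,\nabla v), \]
where $a$ and $h$ are smooth and $a(v)p:p\ge c|p|^2$ for $v$ near 0. By the classical theory of parabolic systems with quadratic growth \cite{GS}, a H\"older continuous weak solution in $L^2_tH^1_x$ has a H\"older continuous spatial gradient. It is then smooth by Schauder estimates.

It remains to extend \eqref{weak} across $\Sigma_*$. Using a countable dense family of test functions, we see that for almost every $t$, $\partial_tu(t)\in L^2_\loc$ and
\begin{equation}\label{slice}
\int_{\R^3\times\{t\}}\partial_tu\cdot\psi+W_p(u,\nabla u):\nabla\psi+W_u(u,\nabla u)\cdot\psi=0,\qquad\psi=\Pi(u)\varphi,
\end{equation}
for all $\varphi\in C_c^\infty(\R^3\setminus\Sigma_*^t)$. Fix such a time, and let $\varphi\in C_c^\infty(\R^3)$. The compact set $\Sigma_*^t\cap\operatorname{supp}\varphi$ has finite $\Hh^1$ measure, and hence zero 2-capacity \cite[Section 4.7]{EG}. So there are smooth functions $0\le\chi_j\le1$, equal to 1 near this set, which tend to 0 in $H^1_\loc$ and almost everywhere. We apply \eqref{slice} to $(1-\chi_j)\varphi$. The term containing $\nabla\chi_j$ tends to 0 by the Cauchy-Schwarz inequality, and the others converge by dominated convergence. Hence \eqref{slice} holds for $\varphi$. Integrating in time gives \eqref{weak}, and Theorem \ref{thA} is proved. \qed

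\end{document}
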